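# The weak Eckhoff conjecture is false, but Tverberg numbers are polynomial in the Radon number

Claude

*Autonomous unpublished manuscript*

**Abstract.** The weak Eckhoff conjecture asserts that the Tverberg numbers of a convexity space with Radon number $r$ satisfy $r_t=O(rt)$. We disprove it by constructing $S_4$-separable spaces with $r_t=\Omega(r^2t)$. We then prove that every convexity space satisfies $r_t\le r^{3+o(1)}t$. In the best previous general bound linear in $t$, the coefficient was about $r^{r^{r^{\log r}}}$. For $S_4$-separable spaces we prove the matching upper bound $r_t=O(r^2t)$. We also reduce the general bound on the colorful Helly number from about $r^{r^{\log r}}$ to $2^{O(r\log r)}$.

## 1. Introduction

A *convexity space* is a nonempty set $X$ with a family $\mathcal C$ of *convex* subsets that contains $\varnothing$ and $X$ and is closed under intersections. Closure under unions of chains is often required as well. Our upper bounds do not use it, and our examples are finite, so they satisfy it. The *hull* $\operatorname{conv}A$ is the smallest convex set containing $A$.

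The *Tverberg number* $r_t$ is the least $N$ such that every set of at least $N$ points has a partition into $t$ parts whose hulls have a common point. The *Radon number* is $r_2$. The *Helly number* is the least $h$ such that every finite family of convex sets with empty intersection has a subfamily of at most $h$ sets with empty intersection. Levi [12] proved that $h<r_2$.

A *halfspace* is a convex set with convex complement. A space is $S_3$ if every convex set can be separated from every point outside it by a halfspace. It is $S_4$ if any two disjoint convex sets can be so separated.

### Previous results

Write $r=r_2$. Calder and Eckhoff conjectured that $r_t\le(r-1)(t-1)+1$, which would make Tverberg's theorem a combinatorial consequence of Radon's; see [7]. Bukh [5] disproved this with spaces having $r=4$ and $r_t\ge 3t-1$. Sums of his example exceed the conjectured value by the additive term $\lfloor (r-1)/3\rfloor$ [8]. This left open the *weak Eckhoff conjecture*, that $r_t=O(rt)$ in every convexity space [4, 6, 8, 11, 14].

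The known upper bounds were as follows.

| Spaces | Bound on $r_t$ | Source |
|---|---|---|
| all | $r^{\lceil\log_2t\rceil}$ | Jamison [10] |
| all | $O_r(t^2\log^2t)$ | Bukh [5] |
| all | about $r^{r^{r^{\log r}}}\,t$ | Pálvölgyi [14] |
| $S_4$ | $O(rt^2\log t)$ | Alon and Smorodinsky [2] |
| $S_4$ | $O(r^2t\log t)$ for $t>r$ | Keller and Smorodinsky [11] |
| $S_3$ | $O(rh\log h)\,t$ | Cho, Holmsen, Jung and Liu [6] |

### New results

All implied constants below are absolute.

**Theorem 1.** For all integers $h\ge2$, $r\ge4h$ and $t\ge2$, there is a finite convexity space that is both $S_3$ and $S_4$, has Helly number $h$ and Radon number at most $r$, and satisfies
$$r_t=\Omega\big(ht\min\{\log t,\,r\}\big).$$

Taking $h=\lfloor r/4\rfloor$ disproves the weak Eckhoff conjecture. It gives $r_t=\Omega(rt\log t)$ for $t\le 2^r$ and $r_t=\Omega(r^2t)$ for $t\ge2^r$.

Our main upper bound shows that the conjecture is true up to a polynomial in $r$, with no separation assumption.

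**Theorem 2.** Every convexity space with Radon number at most $r$ and Helly number at most $h$, where $2\le h\le r$, satisfies
$$r_t=O\big(rh^2\log^{18}h\big)\,t .$$
In particular, $r_t\le r^{3+o(1)}t$ always, and $r_t=O(rt)$ when the Helly number is bounded.

**Theorem 3.** If the space in Theorem 2 is $S_4$, then $r_t=O(rt\min\{h,t\})$.

By Theorems 1 and 3, the supremum of $r_t/t$ over all $t$ and all $S_4$ spaces of Radon number at most $r$ is $\Theta(r^2)$. Theorem 1 also shows that the $S_3$ bound of [6] is sharp up to its logarithm. For general spaces we do not determine the optimal exponent of $r$: it lies between $2$ and $3$. We have not optimized the power of the logarithm.

The upper bounds linear in $t$ come from a selection theorem. Say that a space has property $\mathrm{Sel}(m)$ if, for every finitely supported probability measure $\mu$ on $X$, some point of $X$ lies with probability at least $1/2$ in the hull of $m$ independent samples from $\mu$.

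**Theorem 4.** Every space as in Theorem 2 has $\mathrm{Sel}(m)$ for some $m=O(rh^2\log^{18}h)$. If the space is $S_4$, one can take $m=O(rh)$.

This gives weak $\varepsilon$-nets of size $2\varepsilon^{-m}$ (Lemma 8). An exponent polynomial in $r$ was previously known only under separation assumptions [6, 11].

In the upper bounds we work with sequences of points and allow repetitions. Every sequence of $r$ points has a Radon partition, since two copies of a repeated point can be put in different parts.

## 2. The counterexample

The examples are product spaces, a class going back to Eckhoff (see [7]). The Helly number and the logarithm of the number of factors contribute additively to the Radon number, but multiplicatively to $r_t/t$.

**Proof of Theorem 1.** Let $M=2^{\lceil r/2\rceil}$ and
$$X=[h]^M\times[r^2t].$$
The convex sets are the products $S_1\times\dots\times S_M\times I$, where the $S_j\subseteq[h]$ are arbitrary and $I$ is an interval. The last factor serves only to make points distinct.

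Hulls and intersections are computed coordinatewise. Hence the Helly number is $h$. Two disjoint convex sets are disjoint in some coordinate and can be separated there, so the space is $S_4$. Singletons are convex, so it is also $S_3$.

*The Radon number.* Take $r$ points and consider their $2^r$ ordered partitions $(A,B)$, allowing empty parts. If the hulls are disjoint in a given coordinate $j\le M$, then the partition is determined by the set of values that $A$ takes there. This accounts for at most $M2^h$ partitions in total.

If the hulls are disjoint in the last coordinate, then $A$ is an initial or final segment of the points sorted by that coordinate. This accounts for at most $2r$ partitions. Since $h\le r/4$ and $r\ge8$, we have $M2^h+2r<2^r$. So a Radon partition exists.

*The Tverberg number.* Taking $t-1$ points with each value of the first coordinate shows that $r_t>h(t-1)$. This proves the theorem when $r$ or $t$ is bounded. We may therefore assume that $r$ is large and that
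$$\ell=\big\lfloor\tfrac1{16}\min\{r,\log_2t\}\big\rfloor\ge1 .$$
Put $m=\ell h$, $s=8^\ell$ and $N=2^r$. Then $m\le r^2$, $s\le2^{3r/16}$ and $2s\le t$.

**Claim.** There are $v_1,\dots,v_N\in[h]^M$ such that, for all pairwise disjoint nonempty sets $A_1,\dots,A_s\subseteq[N]$ of size at most $m$, the hulls in $[h]^M$ of the sets $\{v_i:i\in A_j\}$ have no common point.

To prove this, choose the $v_i$ independently and uniformly. Fix $A_1,\dots,A_s$ and one coordinate. Let $Y\subseteq[h]$ be the set of values that occur in this coordinate on each of $A_1,\dots,A_{s-1}$. A given value is missed by $A_j$ with probability at least $(1-1/h)^m\ge4^{-\ell}$. Therefore
$$\mathbb E|Y|/h\le(1-4^{-\ell})^{s-1}\le e^{-\ell}.$$
By Jensen's inequality, $A_s$ misses all of $Y$ with probability at least
$$\mathbb E(1-|Y|/h)^m\ge(1-e^{-\ell})^{\ell h}\ge(1-\ell e^{-\ell})^h\ge2^{-h}.$$
The coordinates are independent, so the $s$ hulls meet with probability at most $\exp(-M2^{-h})\le\exp(-2^{r/4})$. There are at most $N^{ms}\le\exp(r^32^{3r/16})$ choices of $A_1,\dots,A_s$. For large $r$, the union bound proves the claim.

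Now let $n=\lfloor mt/2\rfloor$. Give $i\in[n]$ the *label* $a(i)\in[N]$ with $a(i)\equiv i\pmod N$, and consider the $n$ distinct points $(v_{a(i)},i)\in X$. Suppose they have a Tverberg partition into $t$ parts. At least $t/2$ parts are *small*, meaning of size at most $m$. By the claim, a maximal collection of small parts with pairwise disjoint label sets has fewer than $s$ members.

If $n\le N$, all labels are distinct, so $t/2<s$, a contradiction.

If $n>N$, each label is used at most $2n/N\le mt/N$ times. Every small part uses one of the fewer than $sm$ labels of the maximal collection. Hence $t/2\le sm^2t/N$, which is false for large $r$.

Thus $r_t\ge n+1>\ell ht/2$. ∎

## 3. Colorful Helly and almost independent obstructions

From now on the space has Radon number at most $r$ and Helly number at most $h$.

The *colorful Helly number* is the least $k$ with the following property: given any $k$ finite families of convex sets, each with empty intersection, one can choose one set from each family so that the chosen sets have empty intersection.

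Holmsen and Lee [9] bounded this number by about $r^{r^{\log r}}$. Boxes show that it can be exponential in $r$, and Holmsen [8] asked for better bounds. We use the idea of [9], but with Radon partitions in place of Tverberg partitions, and iterate it.

**Lemma 5.** The colorful Helly number is at most $2^{r\lceil\log_2h\rceil}$.

**Proof.** First suppose that for each $I\subseteq[r]$ we have disjoint convex sets $U_I,V_I$. Then one of the sets
$$C_i=\bigcap_{I\ni i}U_I\cap\bigcap_{I\not\ni i}V_I\qquad(i\in[r])$$
is empty. Otherwise choose $x_i\in C_i$. A Radon partition $(I,[r]\setminus I)$ of these points then gives a point of $U_I\cap V_I$.

Let $\ell=\lceil\log_2h\rceil$, and call the given families colors. We show by induction on $j\le\ell$ that from any $2^{rj}$ colors one can choose at most $2^{\ell-j}$ sets of each color so that the chosen sets have empty intersection. For $j=0$ this is the Helly property.

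Given $2^{r(j+1)}$ colors, divide them into $2^r$ equal groups indexed by $I\subseteq[r]$, and apply the induction hypothesis to each group. Split the sets chosen from group $I$ into two subfamilies, each with at most $2^{\ell-j-1}$ sets of each color. Their intersections $U_I$ and $V_I$ are disjoint. Some $C_i$ is empty, and it uses just one subfamily from each group. This completes the induction, and $j=\ell$ gives the lemma. ∎

The fractional Helly number is at most the colorful Helly number (see [8]), so it obeys the same bound.

For a random convex set $K$ taking finitely many values, put
$$\delta(K)=\min_{x\in X}\mathbb P[x\notin K].$$
The next lemma says that if $\delta(K)>0$, then some $h$ almost independent versions of $K$ never have a common point.

**Lemma 6.** Let $k\ge h$ be at least the colorful Helly number. Let $\pi$ be a probability distribution on a finite set $\Omega$, let $K:\Omega\to\mathcal C$, and suppose that $\delta=\delta(K)>0$ under $\pi$. Then there are a probability distribution $\nu\le\pi/\delta$ on $\Omega$ and a random tuple $(\omega_1,\dots,\omega_h)\in\Omega^h$ such that $\bigcap_jK(\omega_j)=\varnothing$ always, and
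$$\mathbb P[\omega_j=y_j\text{ for all }j\in J]\le(kh)^{|J|}\prod_{j\in J}\nu(y_j)\tag{1}$$
for all $J\subseteq[h]$ and all $y_j\in\Omega$.

**Proof.** Call $\tau\in\Omega^h$ *empty* if $\bigcap_jK(\tau_j)=\varnothing$. Give the empty tuples weights $w_\tau\ge0$ with maximum total $w$, subject to
$$L(y):=\sum_\tau w_\tau\,|\{j:\tau_j=y\}|\le\pi(y)\qquad(y\in\Omega).$$
By maximality, no empty tuple consists only of elements with $L(y)<\pi(y)$. By the Helly property, the sets $K(y)$ for these elements have a common point. So the elements with $L(y)=\pi(y)$ have $\pi$-measure at least $\delta$, and $hw=\sum_yL(y)\ge\delta$. Put $\nu=L/(hw)\le\pi/\delta$.

Draw independent empty tuples $\tau^1,\dots,\tau^k$ with probabilities $w_\tau/w$. Then $\sum_b\mathbb P[\tau^a_b=y]=h\nu(y)$ for each $a$.

Apply the colorful Helly property and then the Helly property. This gives distinct $a_1,\dots,a_h\in[k]$ and indices $b_1,\dots,b_h\in[h]$ such that the tuple $\omega_j=\tau^{a_j}_{b_j}$ is empty. A union bound over the possible values of $(a_j,b_j)_{j\in J}$ gives (1). ∎

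Summing (1) with $J=[h]$ over all empty tuples shows that independent copies $K_1,\dots,K_h$ of $K$ satisfy
$$\mathbb P[K_1\cap\dots\cap K_h=\varnothing]\ge\Big(\frac{\delta(K)}{kh}\Big)^h.\tag{2}$$

Color a sequence of $n$ points independently and uniformly with $g$ colors. Let $P_g(n)$ be the maximum, over all such sequences, of the probability that the hulls of the $g$ color classes have no common point.

**Lemma 7.** Let $k$ be as in Lemma 6 and let $n=hm$. If $P_h(n)\le(2kh(n+1))^{-h}$, then $\mathrm{Sel}(m)$ holds.

**Proof.** Let $K$ be the hull of $m$ independent samples from $\mu$. Draw $n$ independent samples and color them at random with $h$ colors. There are at most $(n+1)^h$ possible vectors of class sizes, and $(m,\dots,m)$ is the most likely. Conditioned on this vector, the $h$ hulls are independent copies of $K$. By (2),
$$(\delta(K)/kh)^h\le(n+1)^hP_h(n),$$
so $\delta(K)\le1/2$. ∎

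The next lemma uses the random equipartition argument of [6] and the greedy argument of [1].

**Lemma 8.** Suppose $\mathrm{Sel}(m)$ holds. Then $r_t\le2mt$. Moreover, for every finitely supported probability measure $\mu$ and every $0<\varepsilon\le1$, some set of at most $2\varepsilon^{-m}$ points meets every convex set of measure at least $\varepsilon$.

**Proof.** Take a sequence of $2mt$ points, and let $x$ be the point given by $\mathrm{Sel}(m)$ for the uniform measure on the sequence. The indices seen in $m$ independent samples can be completed at random to a uniformly distributed $m$-set. So a uniformly random $m$-set has $x$ in its hull with probability at least $1/2$.

In a random partition into $2t$ blocks of size $m$, the expected number of blocks whose hulls contain $x$ is therefore at least $t$. Take $t$ such blocks and distribute the other points among them.

For the second statement, build a set $N$ greedily. Call an $m$-tuple *covered* if its hull meets $N$. If a convex set $C$ with $\mu(C)\ge\varepsilon$ misses $N$, then no tuple in $C^m$ is covered. Add to $N$ the point given by $\mathrm{Sel}(m)$ for $\mu(\cdot\mid C)$. This increases the $\mu^m$-measure of the covered tuples by at least $\varepsilon^m/2$, so there are at most $2\varepsilon^{-m}$ steps. ∎

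## 4. The polynomial upper bound

By Lemma 7, it is enough to find a point that lies with very high probability in the hull of a random subset of density $1/h$. We generate this subset by thresholding a Gaussian vector. At first we allow the point to depend on a *hint*, which is a noisy copy of that vector. With an accurate hint, a centerpoint works. We then remove the hint gradually.

Each step rests on the following observation. If no point works well without a hint, Lemma 6 gives $h$ almost independent random sets with no common point. But a rescaled noisy sum of $h$ independent Gaussian vectors is a valid hint for all $h$ of them at once. The point chosen from this hint must miss one of the sets, so the hint cannot have helped much. Sections 4.1 and 4.2 provide the tools for passing from almost independence to exact independence.

Increasing $h$ and $r$ if necessary, assume $8\le h\le r$. For a positive integer $n$, put
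$$k=2^{r\lceil\log_2h\rceil},\qquad\kappa=\ln(kh),\qquad\beta=\ln\big(4(n+1)^{2h}\big),$$
$$\gamma=(1+\log_2h)(3\kappa+5\beta),\qquad\lambda=2\gamma+2\beta+2\ln h .$$

### 4.1 Sharing the dependence among the rows

Take $\Omega=\{0,1\}^n$, and view $(\omega_1,\dots,\omega_h)$ as a random $h\times n$ array $\omega$ of bits. Given an ordering of the $hn$ cells, let $q_{j,i}$ be the conditional probability of the observed bit in cell $(j,i)$, given the observed bits in all earlier cells. Thus $q_{j,i}$ is a function of $\omega$.

Condition (1) allows a total likelihood ratio of $e^{\kappa h}$. We need an ordering in which no single row is charged much of it. The idea resembles rate splitting in information theory [15].

**Lemma 9.** If $\omega$ satisfies (1), there is a deterministic ordering of the cells such that, with probability at least $e^{-\beta}$,
$$\prod_{i=1}^nq_{j,i}\le e^\gamma\,\nu(\omega_j)\qquad\text{for all }j\in[h].$$

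**Proof.** For $v\in\{0,\dots,n\}^h$, let $\omega|_v$ be the partial array consisting of the first $v_j$ bits of each row $j$. For a partial array $y$, let $p(y)$ be the probability that $\omega$ extends $y$. Let $\bar\nu(y)$ be the corresponding probability for an array with independent rows of law $\nu$. Define the random variables
$$\psi(v)=\ln\frac{p(\omega|_v)}{\bar\nu(\omega|_v)}.$$
Then $\psi(0)=0$, and (1) gives
$$\psi(v)\le\kappa\,|\{j:v_j>0\}|.\tag{3}$$

We claim that, with probability at least $1/2$, both of the following hold:
$$\psi(v')\ge\psi(v)-\beta\qquad\text{for all }v\le v'\text{ (coordinatewise)},\tag{4}$$
$$\psi(v+e_j)\le\psi(v)+\kappa+\beta\qquad\text{for all }v,j\text{ with }v_j<n.\tag{5}$$

For (4), sum over the possible values $y'$ of $\omega|_{v'}$, writing $y=y'|_v$:
$$\mathbb E\,e^{\psi(v)-\psi(v')}=\sum_{y':\,p(y')>0}p(y)\frac{\bar\nu(y')}{\bar\nu(y)}\le1 .$$
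By Markov's inequality and a union bound, (4) fails with probability at most $(n+1)^{2h}e^{-\beta}=1/4$.

If (5) fails, then some observed bit has conditional $\nu$-probability less than $e^{-\kappa-\beta}$, given the preceding bits of its row. At a fixed position of a row with law $\nu$, this happens with probability at most $e^{-\kappa-\beta}$. Each row of $\omega$ has law at most $e^\kappa\nu$. So (5) fails with probability at most $hne^{-\beta}\le1/4$. This proves the claim.

Fix an outcome satisfying (4) and (5). We construct a lattice path from $(n,\dots,n)$ down to $0$. Call row $j$ *active* if $v_j>0$ at the current point $v$.

A *move* of row $j$ decreases $v_j$ one unit at a time. It stops as soon as $v_j=0$ or $\psi$ has dropped by at least $2\kappa+4\beta$ since the move began. By (4) and (5), the drop in one move lies in $[-\beta,\,3\kappa+5\beta]$. A *round* makes one move for each active row, in increasing order of $j$. We perform rounds until $v=0$.

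Suppose a round starts with $a\ge1$ active rows and ends with $a'$. Its total drop is at least $a'(2\kappa+4\beta)-a\beta$. By (3) and (4), it is at most $a\kappa+\beta$. Hence $a'\le a/2$. There are therefore at most $1+\log_2h$ rounds and at most $2h$ moves. In particular, the moves of any one row have total drop at most $\gamma$.

The path is determined by the list of values at which the successive moves stop. So there are at most $(n+1)^{2h}$ possible paths. One of them occurs, together with (4) and (5), with probability at least $\frac12(n+1)^{-2h}\ge e^{-\beta}$.

Traverse this fixed path upwards from $0$, letting the step from $v$ to $v+e_j$ reveal the cell $(j,v_j+1)$. This defines the ordering. The increments of $\psi$ over the steps in direction $j$ sum to $\ln\big(\prod_iq_{j,i}/\nu(\omega_j)\big)$. On the event just described, this sum is at most $\gamma$ for every $j$. ∎

### 4.2 A transport inequality

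Let $\varphi$ be the standard Gaussian density. The following calculation is standard in the theory of transport inequalities; compare [13, 16].

**Lemma 10.** Let $f\ge0$ be constant on $(-\infty,u)$ and on $[u,\infty)$, with $\int f\varphi=1$. Let $W$ be standard Gaussian, and let $T$ be the increasing map for which $T(W)$ has density $f\varphi$. Then
$$\mathbb E\Big[f(T(W))^{-1/2}\,e^{(T(W)-W)^2/8}\Big]\le1 .$$

**Proof.** The map $T$ is continuous. Apart from at most one point, it is smooth and satisfies $f(T(w))\varphi(T(w))T'(w)=\varphi(w)$. We also have the identity $\sqrt{\varphi(a)\varphi(b)}\,e^{(a-b)^2/8}=\varphi(\frac{a+b}2)$. So the expectation equals
$$\int\varphi\Big(\frac{w+T(w)}2\Big)\sqrt{T'(w)}\,dw\le\int\varphi\Big(\frac{w+T(w)}2\Big)\frac{1+T'(w)}2\,dw\le1 .\qquad∎$$

### 4.3 A weak hint does not help much

Put $\eta=1/(2h)$. Let $G$ be a standard Gaussian vector in $\mathbb R^n$. Let $Z$ be independent of $G$, with independent $N(0,\eta)$ coordinates.

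**Proposition 11.** Let $u\in\mathbb R^n$, and let $K:\mathbb R^n\to\mathcal C$ be such that $K(g)$ depends only on the bits $\mathbf 1[g_i\ge u_i]$. Put
$$\delta=\min_x\mathbb P[x\notin K(G)],\qquad\delta'=\mathbb E_Z\min_x\mathbb P_G\big[x\notin K(Z+\sqrt{1-\eta}\,G)\big].$$
Then $\delta'\ge e^{-\lambda}\delta^{1+4/h}$.

**Proof.** Assume $\delta>0$. Since $K$ takes finitely many values, only finitely many points $x$ need be considered. We can thus fix a measurable minimizer $x(Z)$ in the definition of $\delta'$.

Let $\pi=\pi_1\otimes\dots\otimes\pi_n$ be the law of the bits of $G$. Apply Lemma 6 to obtain $\nu$ and the array $\omega$. Order the cells as in Lemma 9.

*Step 1: realize the array using independent Gaussians.* We use sequential monotone transport, as in Talagrand [16]. Let $W_0,W_1,\dots,W_h$ be independent standard Gaussian vectors in $\mathbb R^n$. Process the cells in order. At cell $(j,i)$, given the bits already generated, define
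$$f_{j,i}(y)=\frac{\mathbb P[\omega_{j,i}=b\mid\text{earlier bits}]}{\pi_i(b)},\qquad\text{where }b=\mathbf 1[y\ge u_i].$$
Let $T_{j,i}$ be the map of Lemma 10 for this function. Put $G_{j,i}=T_{j,i}(W_{j,i})$, and generate the bit $\mathbf 1[G_{j,i}\ge u_i]$.

By induction, the generated array has the law of $\omega$, and we identify it with $\omega$. The vectors $G_j=(G_{j,i})_i$ therefore satisfy
$$K(G_1)\cap\dots\cap K(G_h)=\varnothing\quad\text{almost surely.}\tag{6}$$

Put
$$F_j=\prod_if_{j,i}(G_{j,i})=\frac{\prod_iq_{j,i}}{\pi(\omega_j)},\qquad D_j=\|G_j-W_j\|_2^2,\qquad F=\frac{e^\gamma}\delta .$$
Lemma 9 and $\nu\le\pi/\delta$ give
$$\mathbb P[F_j\le F\text{ for all }j]\ge e^{-\beta}.\tag{7}$$

For each $j$ and each measurable $\Psi\ge0$, we also have
$$\mathbb E\big[F_j^{-1/2}e^{D_j/8}\big]\le1,\tag{8}$$
$$\mathbb E\big[F_j^{-1}\Psi(W_1,\dots,W_{j-1},G_j,W_{j+1},\dots,W_h)\big]\le\mathbb E\,\Psi(W_1,\dots,W_h).\tag{9}$$
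Both follow by integrating out the cells from last to first. In (8), each cell of row $j$ contributes a factor whose conditional expectation given the past is at most $1$, by Lemma 10. In (9), given the past, an entry outside row $j$ has density $\varphi$. The entry in cell $(j,i)$ has density $f_{j,i}\varphi$, and the factor $1/f_{j,i}$ turns this into $\varphi$ restricted to $\{f_{j,i}>0\}$.

*Step 2: one hint for all rows.* Realize the hint as
$$Z=\eta\,\big(W_1+\dots+W_h+\sqrt h\,W_0\big).$$
Each coordinate of $Z$ has variance $2h\eta^2=\eta$, and has covariance $\eta$ with the same coordinate of $W_j$ for each $j\in[h]$. So $W_j-Z$ is independent of $Z$ and has independent $N(0,1-\eta)$ coordinates. Consequently
$$\mathbb P[x(Z)\notin K(W_j)]=\delta'\qquad(j\in[h]).\tag{10}$$

By (6), the point $x(Z)$ misses some $K(G_j)$. By (7), we can therefore fix $j$ such that the event $\mathcal E=\{F_j\le F\}$ satisfies
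$$\mathbb P[\mathcal E\text{ and }x(Z)\notin K(G_j)]\ge e^{-\beta}/h.\tag{11}$$

Let $Z'=Z+\eta(G_j-W_j)$. This is the hint computed with $G_j$ in place of $W_j$. Apply (9) for each fixed value of $W_0$, and then use (10). This gives
$$\mathbb P[\mathcal E\text{ and }x(Z')\notin K(G_j)]\le F\delta'.\tag{12}$$

*Step 3: compare the two hints.* Condition on $W_1,\dots,W_h$. These determine $G_j$, $D_j$ and $\mathcal E$. Let $a$ and $a'$ be the conditional probabilities of $x(Z)\notin K(G_j)$ and $x(Z')\notin K(G_j)$, respectively.

Conditionally, $Z$ and $Z'$ are Gaussian with covariance $\eta^2h\,\mathrm{Id}$, and their means are at distance $\eta\sqrt{D_j}$. The density of the first law with respect to the second therefore has second moment $e^{D_j/h}$. By Cauchy–Schwarz, $a\le(a'e^{D_j/h})^{1/2}$. Applying Cauchy–Schwarz again, with (11) and (12),
$$\frac{e^{-2\beta}}{h^2}\le\big(\mathbb E[\mathbf 1_{\mathcal E}a]\big)^2\le\mathbb E[\mathbf 1_{\mathcal E}a']\;\mathbb E[\mathbf 1_{\mathcal E}e^{D_j/h}]\le F\delta'\;\mathbb E[\mathbf 1_{\mathcal E}e^{D_j/h}].$$
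Since $h\ge8$, Jensen's inequality and (8) give
$$\mathbb E[\mathbf 1_{\mathcal E}e^{D_j/h}]\le\big(\mathbb E[\mathbf 1_{\mathcal E}e^{D_j/8}]\big)^{8/h}\le F^{4/h}.$$
Hence $\delta'\ge e^{-2\beta}h^{-2}F^{-1-4/h}\ge e^{-\lambda}\delta^{1+4/h}$. ∎

### 4.4 An accurate hint is enough

Fix points $p_1,\dots,p_n\in X$. Define $u\in\mathbb R$ by $\mathbb P[N(0,1)\ge u]=1/h$. Since $h\ge8$, we have $1\le u\le\sqrt{2\ln h}$. Put
$$K(g)=\operatorname{conv}\{p_i:g_i\ge u\}.$$
For $0<s\le1$, let $Y$ be independent of $G$, with independent $N(0,1-s)$ coordinates, and define
$$\Delta(s)=\mathbb E_Y\min_x\mathbb P_G\big[x\notin K(Y+\sqrt s\,G)\big].$$
Thus $\Delta(1)$ is the failure probability of the best fixed point for a random subset of density $1/h$.

For each fixed $Y$, apply Proposition 11 to the map $g\mapsto K(Y+\sqrt s\,g)$. The coordinates of $Y+\sqrt s\,Z$ have variance $1-(1-\eta)s$. Averaging over $Y$ and using Jensen's inequality, we obtain
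$$\Delta\big((1-\eta)s\big)\ge e^{-\lambda}\Delta(s)^{1+4/h}.\tag{13}$$

**Lemma 12.** If $s\le1/(8\ln^2h)$, then $\Delta(s)\le2\exp(-e^{-9}n/h^2)$.

**Proof.** Let $I=\{i:Y_i\ge u+1/u\}$. Since $s\le1/(2u^2)\le1/2$,
$$\frac{u+1/u}{\sqrt{1-s}}\le(u+1/u)(1+s)\le u+2/u .$$
Using the tail bound $1/h\le\varphi(u)/u$, we get
$$\mathbb P[i\in I]\ge\frac{\varphi(u+3/u)}u\ge e^{-8}\frac{\varphi(u)}u\ge\frac{e^{-8}}h .$$
By the Chernoff bound, $|I|\ge e^{-8}n/(2h)$ except with probability at most $\exp(-e^{-8}n/(8h))\le\exp(-e^{-9}n/h^2)$.

Fix $Y$ for which $I$ is this large. Consider the sets $J\subseteq I$ with $|I\setminus J|<|I|/h$. Any $h$ of them share an index. By the Helly property, some point $x$ lies in $\operatorname{conv}\{p_i:i\in J\}$ for all of them.

So $x\notin K(Y+\sqrt s\,G)$ only if at least $|I|/h$ indices $i\in I$ have $\sqrt s\,G_i<-1/u$. These events are independent, and each has probability at most $\exp(-1/(2u^2s))\le h^{-2}$. By the Chernoff bound, the probability that at least $|I|/h$ of them occur is at most
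$$(e/h)^{|I|/h}\le e^{-|I|/h}\le\exp(-e^{-9}n/h^2).\qquad∎$$

### 4.5 Proof of Theorem 2 and the general case of Theorem 4

Let $A$ be a large absolute constant, and put
$$m=\lceil Arh^2\ln^{18}h\rceil,\qquad n=hm.$$
We have $\kappa=O(r\ln h)$. Since $8\le h\le r$ implies $h\ln r\le r\ln h$, we also have $\beta=O(h\ln(Ar))=O(r\ln h\ln A)$. Therefore
$$\lambda=O(r\ln^2h\,\ln A),$$
with an implied constant independent of $A$.

We claim that $\Delta(1)\le e^{-h\lambda}$ for every choice of $p_1,\dots,p_n$. Suppose not. Put $s_j=(1-\eta)^j$ and $L_j=-\ln\Delta(s_j)$. Then $L_0<h\lambda$, and (13) gives
$$L_{j+1}+h\lambda\le(1+4/h)(L_j+h\lambda).$$
Let $N$ be the first index with $s_N\le1/(8\ln^2h)$. Then $s_N\ge1/(16\ln^2h)$, so
$$(1+4/h)^N\le e^{8\eta N}\le s_N^{-8}\le(16\ln^2h)^8 .$$
It follows that
$$L_N\le2h\lambda\,(16\ln^2h)^8=O(rh\ln^{18}h\,\ln A).$$
On the other hand, Lemma 12 gives $L_N\ge e^{-9}Arh\ln^{18}h-\ln2$. For large $A$ these bounds contradict each other, which proves the claim.

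In a uniformly random $h$-coloring of $p_1,\dots,p_n$, each color class is a random subset of density $1/h$. The point attaining $\Delta(1)$ thus lies in all $h$ hulls except with probability at most $he^{-h\lambda}$. Since $e^\lambda\ge e^{\kappa+\beta}\ge4kh(n+1)$,
$$P_h(n)\le he^{-h\lambda}\le(2kh(n+1))^{-h}.$$
Lemmas 5 and 7 give $\mathrm{Sel}(m)$, and Lemma 8 gives $r_t\le2mt$. ∎

## 5. The sharp bound for $S_4$ spaces

Assume now that the space is $S_4$. A Radon partition cannot be cut out by a halfspace, so the halfspaces have VC-dimension less than $r$. By the Sauer–Shelah lemma, the number of their traces on a sequence of $n$ points is at most
$$\sum_{i<r}\binom ni\le\theta^{-r}(1+\theta)^n\qquad(0<\theta\le1).\tag{14}$$

The arguments in [2, 11] count tuples of halfspaces all at once. We choose the halfspaces recursively, which removes the logarithmic loss.

**Lemma 13.** If $g$ is a power of two, then $P_g(n)\le32^{rg}e^{-n/(2g)}$ for all $n\ge0$.

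**Proof.** We prove by induction on $g$ the stronger bound
$$P_g(n)\le B_g(1-\alpha_g)^n,\qquad B_g=\Big(\frac{32^{g-1}}{g^2}\Big)^r,\qquad\alpha_g=\frac1{2g}+\frac1{2g^2}.$$
It holds for $g=1$, with the convention $0^0=1$.

Divide $2g$ colors into $g$ *left* and $g$ *right* colors. Suppose the $2g$ hulls have no common point. By $S_4$, some halfspace $H$ contains the intersection of the right hulls and misses the intersection of the left hulls. Since $H$ and its complement are convex, both of the following hold:

- The $g$ left classes, restricted to $H$, have hulls with no common point.
- The $g$ right classes, restricted to $X\setminus H$, have hulls with no common point.

These two events depend on $H$ only through its trace. Fix a trace, containing $n'$ points. The events are then independent, since they concern disjoint sets of indices.

The number of left-colored points in the trace is $\mathrm{Bin}(n',1/2)$. Given which points these are, their colors are independent and uniform among the left colors. By induction, the first event has probability at most
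$$B_g\,\mathbb E(1-\alpha_g)^{\mathrm{Bin}(n',1/2)}=B_g(1-\alpha_g/2)^{n'}.$$
Likewise, the second has probability at most $B_g(1-\alpha_g/2)^{n-n'}$.

Sum over the traces, using (14) with $\theta=1/(8g^2)$:
$$P_{2g}(n)\le(8g^2)^rB_g^2\Big(1-\frac{\alpha_g}2+\frac1{8g^2}\Big)^n=B_{2g}(1-\alpha_{2g})^n.\qquad∎$$

**Proof of Theorem 3 and the $S_4$ case of Theorem 4.** Choose a power of two $g$ with $t\le g<2t$. By Lemma 13, $P_g(n)<1$ for $n\ge7rg^2$. Merging parts gives $r_t=O(rt^2)$.

For the other bound, round $h$ up to a power of two, so that $h\le2r$. We first show that the colorful Helly number is at most $k=16^r$.

Take $k$ families, each with empty intersection. Reduce each to a list of $h$ sets with empty intersection, allowing repetitions. By $S_4$, we can enlarge the sets of a list to halfspaces, one at a time, keeping the intersection empty.

By Assouad's bound [3], a set system of VC-dimension less than $r$ has dual VC-dimension less than $2^r$. By Sauer–Shelah, our $kh$ halfspaces therefore divide $X$ into at most $(kh+1)^{2^r}$ cells.

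Choose one halfspace from each list independently and uniformly. A given cell lies in all the chosen halfspaces with probability at most $(1-1/h)^k\le e^{-k/h}$. Since $k/h>2^r\ln(kh+1)$, some choice has empty intersection. The corresponding original sets then have empty intersection as well.

Now let $m=Arh$ and $n=hm$, where $A$ is a sufficiently large absolute integer. Lemma 13 gives
$$P_h(n)\le\big(32^re^{-Ar/2}\big)^h\le(2kh(n+1))^{-h}.$$
Lemma 7 gives $\mathrm{Sel}(m)$, and Lemma 8 gives $r_t=O(rht)$. ∎
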